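\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.8in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textbf{Nonisomorphism of ball algebras of different dimensions via a localization property}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ball algebra $A(\B_n)$ is isomorphic to a complemented subspace of $A(\B_m)$ only if $n\leq m$. Thus the ball algebras are pairwise nonisomorphic as Banach spaces, which settles the dimension problem for them. The same holds for their duals, and the balls may be replaced by arbitrary smooth strictly pseudoconvex domains. The proof counts the linear conditions that a holomorphic function must satisfy in order to remain almost holomorphic after multiplication by a cut-off. This count survives an arbitrary factorization of the identity, because the kernel of such a factorization has an atomic part.
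\end{abstract}

\section{Introduction}

{\renewcommand{\thefootnote}{}\footnotetext{Keywords: ball algebra, complemented subspaces, Heisenberg group.}\footnotetext{MSC 2020 classification: 46E15, 46B03, 32A38.}}

For a bounded domain $\Omega\subset\C^n$, let $A(\Omega)$ be the space of continuous functions on $\overline\Omega$ that are holomorphic in $\Omega$, with the supremum norm. Let $\B_n$ be the Euclidean unit ball of $\C^n$ and $\mathbb D^k$ the polydisc. A theorem of G.~M.~Henkin \cite{H68} (1968) shows that the Banach space $A(\Omega)$ remembers something about $\Omega$:

\begin{theorem}\label{th.Henkin}
If $n\geq1$ and $k\geq2$, then $A(\B_n)$ and $A(\mathbb D^k)$ are not isomorphic.
\end{theorem}

The \emph{dimension problem} asks whether this Banach space remembers the number of variables; see \cite{Pe} and \cite{GK} for its history. Theorem \ref{th.Henkin} rests on the fact that $A(\B_n)^*$ is the direct sum of an $L^1$-space and a separable space, and this is true for every $n$. Two later results give positive answers to parts of the problem:

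\begin{itemize}
\item[(i)] B.~S.~Mityagin and A.~Pe\l czy\'nski \cite{MP} (1976) proved that $A(\B_n)$, $n\geq2$, is not isomorphic to the disc algebra. They used the separability of the annihilator of the disc algebra, a property which only singles out $n=1$.

\item[(ii)] J.~Bourgain \cite{Bo} (1984) proved that the polydisc algebras are pairwise nonisomorphic. His invariant is built from multi-indexed martingales and reflects the product structure of the domain.
\end{itemize}

To our knowledge, no two of the spaces $A(\B_n)$, $n\geq2$, have been distinguished so far. Closely related spaces do forget the dimension. The spaces $C(\partial\B_n)$ are all isomorphic by Milutin's theorem, and so are the Hardy spaces $H^p(\B_n)$ for fixed $1\le p<\infty$, by a theorem of P.~Wojtaszczyk \cite{Wo}.

\bigskip

Our starting point is the recent paper \cite{CW} of E.~Curc\u a and M.~Wojciechowski. Extending another theorem of Henkin \cite{H67}, they show that spaces of fields on the torus defined by homogeneous constraints are not complemented in the ambient function space. They average a hypothetical projection over translations, and then extract from its kernel, by a Wiener type theorem, a quantity which plays the role of the atom at the origin. For $n\geq 2$ the ball algebra is also defined by a differential constraint, namely the tangential Cauchy--Riemann equations on the sphere. An isomorphism between two ball algebras cannot be averaged, but we shall see that the atom is still there. The main result is the following.

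\begin{theorem}\label{th.main}
Let $\Omega\subset\C^n$ and $G\subset\C^m$ be bounded strictly pseudoconvex domains with $C^\infty$ boundaries, where $n>m\geq1$. Then:
\begin{itemize}
\item[(a)] $A(\Omega)$ is not isomorphic to a complemented subspace of $A(G)$;
\item[(b)] $A(\Omega)^*$ is not isomorphic to a complemented subspace of $A(G)^*$.
\end{itemize}
In particular, the Banach spaces $A(\B_1),A(\B_2),A(\B_3),\dots$ are pairwise nonisomorphic, and so are their duals.
\end{theorem}

\begin{remark}
For balls the condition $n>m$ is sharp. The proof also excludes weak$^*$ continuous isomorphisms between $H^\infty(\B_n)$ and $H^\infty(\B_m)$ when $n\neq m$. See Theorem \ref{th.balls}.
\end{remark}

The dimension is detected by what we call the \emph{localization property}. Let $\psi\geq0$ be a member of a fine partition of unity on the boundary. How many linear conditions must be imposed on a holomorphic function $F$ to make $\psi F$ holomorphic up to an error of size $\eps$? In $\C^m$, for a suitable partition, roughly $\eps^{-2m}$ conditions suffice (Lemma \ref{lem.upper}). In $\C^n$, $n\geq2$, roughly $\eps^{-(2n-1)}$ conditions are necessary, whatever the nonnegative cut-off is (Lemma \ref{lem.lower}). The second exponent comes from the isoperimetric inequality on the Heisenberg group. The atomic part of a factorization carries partitions of unity on $\partial G$ to nonnegative cut-offs on $\partial\Omega$, and this forces $2n-1\leq2m$.

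Some of these ideas have well-known ancestors. Representing an operator by a family of measures and isolating the atoms is a method of N.~Kalton \cite{Ka}. The localization property is a quantitative form of the tightness of B.~Cole and T.~Gamelin \cite{CG}. The fact that singular values of commutators and Hankel operators cannot decay faster than a rate fixed by the dimension is due to S.~Janson and T.~Wolff \cite{JW} and, on the ball, to M.~Feldman and R.~Rochberg \cite{FR}. We do not use these results, since we need a bound that is uniform over all nonnegative integrable symbols.

Section \ref{sec.prelim} contains the geometric preliminaries and the extraction of the atomic part. Section \ref{sec.loc} defines the localization property and proves the two estimates. They are combined in Section \ref{sec.proj}. Two auxiliary facts are deferred to the Appendix.

\bigskip

\noindent\textbf{Notation and conventions.} Banach spaces are complex, and measures are finite Borel measures unless they are Haar measures. We write $a\lesssim b$ when $a\leq Cb$, and $a\sim b$ when also $b\lesssim a$. The constants may depend on the domains and on fixed exponents and operators, but never on the parameters $\eps,s,r$ or on the functions being estimated.

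From now on, domains are bounded and strictly pseudoconvex, with $C^\infty$ boundary. We put $\Sigma:=\partial\Omega$, denote by $\sigma$ the normalized surface measure on $\Sigma$ and by $v$ the volume, and regard $A(\Omega)$ as a subspace of $C(\Sigma)$. If $Y\subset C(K)$ and $\nu$ is a measure on $K$, then $[\nu]\in Y^*$ is the functional defined by $\nu$. Finally,
\[
P(\Omega):=\overline{\{[g\sigma]\mid g\in L^1(\sigma)\}}\subset A(\Omega)^*.
\]

\section{Support functions and kernels of operators}\label{sec.prelim}

We need two classical tools, a holomorphic support function and a weighted reproducing formula. They come from \cite{Fo} and \cite{BA}, as explained in the Appendix.

\begin{proposition}\label{prop.Phi}
Let $\Omega\subset\C^n$, $n\geq1$. On a neighborhood $\mathcal O$ of $\overline\Omega$ there is a smooth real function $\delta$, with $\Omega=\{\delta>0\}$ and $d\delta\neq0$ on $\Sigma$, and on $\mathcal O\times\mathcal O$ there are smooth functions $q_j(z,w)$, holomorphic in $z$, with $q_j(w,w)=-\partial\delta/\partial w_j(w)$, such that
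\[
\Phi(z,w):=\delta(w)+\sum_{j=1}^nq_j(z,w)(w_j-z_j)
\]
satisfies
\begin{equation}\label{RePhi}
\re\Phi(z,w)\gtrsim\delta(z)+\delta(w)+|z-w|^2,\qquad z,w\in\overline\Omega.
\end{equation}
Moreover, for every integer $N\geq1$ there is a function $c_N(z,w)$, continuous on $\overline\Omega\times\overline\Omega$ and holomorphic in $z$, such that
\begin{equation}\label{repr}
F(z)=\int_\Omega\mathcal K_N(z,w)F(w)\,dv(w),\qquad
\mathcal K_N(z,w):=\frac{c_N(z,w)\,\delta(w)^N}{\Phi(z,w)^{n+1+N}},
\end{equation}
for all $F\in A(\Omega)$ and $z\in\Omega$.
\end{proposition}

For the ball one takes $\delta(w)=1-|w|^2$ and $\Phi(z,w)=1-\langle z,w\rangle$. Then $c_N$ is a constant and \eqref{repr} is the usual weighted Bergman formula \cite[Section 7.1]{Ru}.

Put $\rho(z,w):=|\Phi(z,w)|^{1/2}$, and write $\partial\delta(w)\xi:=\sum_j\xi_j\,\partial\delta/\partial w_j(w)$. For $z,w\in\Sigma$, Taylor's formula gives $\re\partial\delta(w)(z-w)=O(|z-w|^2)$. Hence, by \eqref{RePhi},
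\begin{equation}\label{box}
\rho(z,w)^2\sim|\im\partial\delta(w)(z-w)|+|z-w|^2,\qquad z,w\in\Sigma.
\end{equation}

\begin{lemma}\label{lem.geom}
For $z,w,a\in\overline\Omega$ and $t,h>0$ we have
\begin{gather}
|\rho(z,a)-\rho(w,a)|\lesssim\rho(z,w)\sim\rho(w,z),\label{lip}\\
v\{w\in\Omega\mid\rho(z,w)\leq t,\ \delta(w)\leq h\}\lesssim t^{2n}\min(h,t^2).\label{vol}
\end{gather}
For $a\in\Sigma$ we have $\sigma\{z\in\Sigma\mid\rho(z,a)\leq t\}\sim\min(t^{2n},1)$.
\end{lemma}

\noindent\textbf{Proof.} We have
\[
\partial\Phi/\partial z_j(w,a)=-q_j(z,w)+O(|w-a|+|z-w|).
\]
Taylor's formula therefore gives
\[
\Phi(z,a)-\Phi(w,a)=\Phi(z,w)-\delta(w)+O(|z-w||w-a|+|z-w|^2).
\]
By \eqref{RePhi} it follows that
\[
|\rho(z,a)^2-\rho(w,a)^2|\lesssim\rho(z,w)^2+\rho(z,w)\rho(w,a).
\]
If $\rho(w,a)>\rho(z,w)$, we divide by $\rho(z,a)+\rho(w,a)$. Otherwise both $\rho(z,a)$ and $\rho(w,a)$ are $\lesssim\rho(z,w)$. This proves the first part of \eqref{lip}. The second part follows by taking $a=z$, since $\rho(z,z)^2=\delta(z)\lesssim\rho(z,w)^2$.

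The measure estimates are clear when $t$ is bounded away from $0$. For small $t$ we may assume that $z$ is close to $\Sigma$, as otherwise the set in \eqref{vol} is empty. Near $z$ we use as coordinates of $w$ the numbers $\delta(w)$ and $\im\partial\delta(z)(w-z)$, together with the orthogonal projection of $w-z$ on $\ker\partial\delta(z)$. On the set in \eqref{vol} these coordinates are $O(\min(h,t^2))$, $O(t^2)$ and $O(t)$, respectively. This gives \eqref{vol}. The same coordinates, centered at $a$, and \eqref{box} give the last assertion.\hfill$\square$

\bigskip

Let now $n\geq2$, and let $\He=\mathbb R^{2n-2}\times\mathbb R$ be the Heisenberg group. We denote by $X_1,\dots,X_{2n-2}$ its standard left-invariant horizontal vector fields, ordered so that $X_0:=[X_1,X_2]$ spans the center. All these fields are divergence free for the Haar measure $dx$. We write $\nabla u:=(X_1u,\dots,X_{2n-2}u)$ and denote the dilations by $x\mapsto t\cdot x$. The Kor\'anyi metric $d$ is left-invariant, homogeneous, and smooth off the diagonal. Its balls $B(x,t)$ have measure $ct^Q$, where
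\[
Q:=2n.
\]

\begin{lemma}\label{lem.chart}
Every point of $\Sigma$ has a neighborhood which can be smoothly identified with a neighborhood of $\overline B(0,4)\subset\He$, the point corresponding to $0$, so that $X_1,\dots,X_{2n-2}$ span the complex tangent spaces of $\Sigma$. In such a chart, for $x\in\overline B(0,2)$ and $0<t\leq1$,
\begin{equation}\label{chart}
|\Phi(\cdot,x)|\lesssim t^2\ \text{ on }B(x,t),\qquad
|\Phi(\cdot,x)|\gtrsim t^2\ \text{ on }\Sigma\setminus B(x,t).
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} By strict pseudoconvexity, $\vartheta:=\im\partial\delta$ is a contact form on $\Sigma$. Its kernel is the complex tangent bundle. Darboux's theorem, followed by a dilation, provides the chart.

On compact sets, the quantity $|\vartheta_x(z-x)|+|z-x|^2$ changes only by bounded factors when we change coordinates or multiply $\vartheta$ by a nonvanishing function. On $\He$ it is locally comparable to $d(z,x)^2$. Thus \eqref{box} gives $\rho\sim d$ on $\overline B(0,4)$. Outside this ball we use \eqref{RePhi}.\hfill$\square$

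\bigskip

The next proposition takes the place of the averaging and of Wiener's theorem in \cite{CW}. Points of $\Sigma\times K\times\Sigma$ are written $(x,y,x')$.

\begin{proposition}\label{prop.atom}
Let $K$ be a compact metric space and $Y$ a closed subspace of $C(K)$. Suppose that $S:P(\Omega)\to Y^*$ and $T:Y^*\to A(\Omega)^*$ are bounded operators and that $TS$ is the inclusion map. Then there are complex measures $\pi$ on $\Sigma\times K$ and $\Theta$ on $\Sigma\times K\times\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] The $x$-marginals of $|\pi|$ and $|\Theta|$ are absolutely continuous with respect to $\sigma$.
\item[(ii)] For $h\in C(\Sigma)$, the $y$-marginal $\nu_h$ of $h(x)\pi$ satisfies $[\nu_h]=S[h\sigma]$, and
\begin{equation}\label{triple}
\langle T[\psi\nu_h],f\rangle=\int h(x)\psi(y)f(x')\,d\Theta,\qquad\psi\in C(K),\ f\in A(\Omega).
\end{equation}
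\item[(iii)] There are a compact set $L\subset K$, a continuous map $\phi:L\to\Sigma$ and a continuous unimodular function $\theta$ on $L$ such that the set
\[
\Gamma:=\{(\phi(y),y,\phi(y))\mid y\in L\}
\]
satisfies $|\Theta|(\Gamma)>0$, and $\Theta=\theta(y)|\Theta|$ on $\Gamma$.
\end{itemize}
\end{proposition}

\noindent\textbf{Proof.} We first recall a standard representation. Let $\lambda$ be a positive measure, $M$ a compact metric space, $X\subset C(M)$ a subspace, and $R:L^1(\lambda)\to X^*$ a bounded operator. Then there is a bounded, weak$^*$ Borel family $(\mu_u)$ of measures on $M$ such that
\[
\langle Rg,F\rangle=\int g(u)\Big(\int F\,d\mu_u\Big)d\lambda(u).
\]
Indeed, the transposed operator $X\to L^\infty(\lambda)$ extends to $C(M)$, because $L^\infty(\lambda)$ is injective. One then chooses Borel representatives on a countable dense $\mathbb Q[i]$-subspace of $C(M)$, discards a null set, and applies the Riesz representation theorem.

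Let $(\pi_x)$ represent the operator $g\mapsto S[g\sigma]$. Put $d\pi:=d\pi_x(y)\,d\sigma(x)$, and let $\lambda$ be the $y$-marginal of $|\pi|$. Let $(\mu_y)$ represent the operator $g\mapsto T[g\lambda]$ on $L^1(\lambda)$, and put
\[
d\Theta:=d\mu_y(x')\,d\pi(x,y).
\]
Then (i) is clear. Since $\psi\nu_h$ is absolutely continuous with respect to $\lambda$, we also have (ii).

Taking $\psi=1$ in \eqref{triple}, we get $\int h(x)f(x')\,d\Theta=\int hf\,d\sigma$. For each $k$, the map $x\mapsto e^{-k\Phi(\cdot,x)}$ is continuous from $\Sigma$ to $A(\Omega)$. Hence $e^{-k\Phi(x',x)}$ is a uniform limit of sums of products $h(x)f(x')$, and
\[
\int e^{-k\Phi(x',x)}\,d\Theta=\int e^{-k\Phi(x,x)}\,d\sigma=1.
\]
Letting $k\to\infty$ and using \eqref{RePhi}, we obtain
\begin{equation}\label{diag}
\Theta(\{x=x'\})=1.
\end{equation}

By the definition of $\Theta$, its restriction to $\{x=x'\}$ is carried by the points $(x,y,x)$ with $\mu_y(\{x\})\neq0$. Each such point belongs to one of the Borel sets
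\[
\Gamma_V:=\{(x,y,x)\mid x\in V,\ |\mu_y|(\{x\})>\tfrac12|\mu_y|(V)\},
\]
where $V$ runs through a countable base of $\Sigma$. By \eqref{diag}, $|\Theta|(\Gamma_V)>0$ for some $V$. Lusin's theorem gives a compact set $\Gamma\subset\Gamma_V$ of positive $|\Theta|$-measure on which $d\Theta/d|\Theta|$ is continuous and unimodular. The set $\Gamma_V$ has at most one point over each $y$. Thus the coordinate $y$ maps $\Gamma$ homeomorphically onto a compact set $L$, and (iii) follows.\hfill$\square$

\section{The localization property}\label{sec.loc}

The space $C(K)$ is stable under multiplication by cut-off functions. The following definition measures how far a subspace is from having this stability.

\bigskip

\noindent\textbf{The localization property.} Let $K$ be a compact metric space, $Y$ a closed subspace of $C(K)$, and $\alpha\geq0$. We say that $Y$ has the \emph{localization property of order $\alpha$} if there is a constant $C$ such that, for every $\eps\in(0,1/2)$ and every $s>0$, one can find finite families of
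\begin{itemize}
\item[(L1)] continuous functions $\psi_j\geq0$, with supports of diameter at most $s$ and $\sum_j\psi_j=1$;
\item[(L2)] continuous functions $e_j\geq0$, with $\sum_je_j\leq C\eps$;
\item[(L3)] closed subspaces $Y_j\subset Y$, of codimension at most $C\eps^{-\alpha}$,
\end{itemize}
such that for every $j$ and every $F\in Y_j$ there is $H\in Y$ with
\begin{equation}\label{loc}
|\psi_jF-H|\leq\|F\|\,e_j\quad\text{on }K.
\end{equation}

\bigskip

It is essential that the codimension bound does not depend on $s$. We shall use \eqref{loc} in dual form. If $\nu$ is a measure annihilating $Y$, then $|\int\psi_jF\,d\nu|\leq\|F\|\int e_j\,d|\nu|$ for $F\in Y_j$. By the Hahn--Banach theorem,
\begin{equation}\label{locdual}
\dist_{Y^*}([\psi_j\nu],Y_j^\perp)\leq\int e_j\,d|\nu|.
\end{equation}

\subsection{The localization property of $A(G)$}

\begin{lemma}\label{lem.upper}
If $G\subset\C^m$, then $A(G)\subset C(\partial G)$ has the localization property of every order $\alpha>2m$.
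\end{lemma}

\noindent\textbf{Proof.} In this proof $\delta,\Phi,\rho$ and $\mathcal K_N$ refer to $G$, so that $n$ is replaced by $m$ in Proposition \ref{prop.Phi} and Lemma \ref{lem.geom}. Fix an integer $N\geq1$ with $2m(1+1/N)<\alpha$. It suffices to produce, for all small $s$, families as above with supports of diameter $\lesssim s$.

\medskip

\textbf{The partition of unity.} Choose a maximal family $(a_j)$ in $\partial G$ with $\rho(a_i,a_j)\geq s$ for $i\neq j$. By Lemma \ref{lem.geom}, there is a constant $C_1\geq 1$ such that the sets $\{\rho(\cdot,a_j)\leq C_1s\}$ cover $\partial G$. For a small constant $c$, the sets $\{\rho(\cdot,a_j)\le cs\}$ are disjoint. Comparing surface measures, we get
\begin{equation}\label{count}
\#\{j\mid\rho(z,a_j)\leq ts\}\lesssim t^{2m},\qquad z\in\overline G,\ t\geq1.
\end{equation}
On $\overline G$ define
\[
\chi_j:=\min\Big\{1,\Big(2-\frac{\rho(\cdot,a_j)}{C_1s}\Big)_+\Big\},\qquad
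\psi_j:=\frac{\chi_j}{\max(1,\sum_i\chi_i)}.
\]
Then $\sum_j\psi_j=1$ on $\partial G$, and $\psi_j$ is supported in $\{\rho(\cdot,a_j)\leq2C_1s\}$. By \eqref{lip} and \eqref{count},
\begin{equation}\label{psilip}
|\psi_j(z)-\psi_j(w)|\lesssim\min(1,\rho(z,w)/s),\qquad z,w\in\overline G.
\end{equation}
We now fix $j$ and write $a:=a_j$, $\psi:=\psi_j$ and $\langle w\rangle:=1+\rho(w,a)/s$.

\medskip

\textbf{The subspace.} Consider the region
\[
\mathcal R:=\{w\in G\mid\langle w\rangle\leq\eps^{-1/N},\ \delta(w)\geq\eps^2s^2\}.
\]
We claim that there is a closed subspace $Y_j\subset A(G)$, of codimension $\lesssim\eps^{-\alpha}$, such that
\begin{equation}\label{small}
|F|\leq\eps\|F\|\quad\text{on }\mathcal R,\qquad F\in Y_j.
\end{equation}
For $w\in G$ introduce the Hermitian norm and the ellipsoids
\[
\|\xi\|_w^2:=\frac{|\partial\delta(w)\xi|^2}{\delta(w)^2}+\frac{|\xi|^2}{\delta(w)},\qquad
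\mathcal E(w,c):=\{z\mid\|z-w\|_w<c\}.
\]
Fix a small $c>0$. By Taylor's formula, $\mathcal E(w,c)\subset G$, and for $z\in\mathcal E(w,c)$ we have
\[
\delta(z)\sim\delta(w),\qquad\|\cdot\|_z\sim\|\cdot\|_w,\qquad\rho(z,w)^2\lesssim\delta(w).
\]
Also $v(\mathcal E(w,c))\sim\delta(w)^{m+1}$.

Fix $c'>0$ much smaller than $c$, and choose a maximal family $(w_i)$ in $\mathcal R$ for which the ellipsoids $\mathcal E(w_i,c')$ are disjoint. By the comparability of the norms, the ellipsoids $\mathcal E(w_i,c/2)$ cover $\mathcal R$. Each $\mathcal E(w_i,c')$ has mass $\sim1$ for the measure $\delta^{-m-1}dv$, and lies in a region
\[
\rho(\cdot,a)\lesssim\eps^{-1/N}s,\qquad\delta\gtrsim\eps^2s^2.
\]
Summing \eqref{vol} over dyadic values of $h$, we see that this region has mass $\lesssim\eps^{-2m(1+1/N)}$. The same bound therefore holds for the number of points $w_i$.

Let $Y_j$ consist of the functions whose derivatives of order less than $\lceil\log_2(1/\eps)\rceil$ vanish at every $w_i$. The Schwarz lemma on $\mathcal E(w_i,c)$ gives \eqref{small}. The codimension of $Y_j$ is
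\[
\lesssim\eps^{-2m(1+1/N)}\log^m(1/\eps)\lesssim\eps^{-\alpha}.
\]

\medskip

\textbf{The holomorphic approximation.} Put $b:=(1+\Phi(\cdot,a)/s^2)^{-N}$. Since $\re\Phi\geq0$, this is an invertible element of $A(G)$, and $|b(w)|\sim\langle w\rangle^{-2N}$. Let $F\in Y_j$ with $\|F\|\leq1$. Then $|bF|\leq1$ everywhere, and
\begin{equation}\label{bF}
|b(w)F(w)|\lesssim\eps\langle w\rangle^{-N}\quad\text{whenever }\delta(w)\geq\eps^2s^2.
\end{equation}
Indeed, either $w\in\mathcal R$ and \eqref{small} applies, or $\langle w\rangle^{-N}<\eps$. Define a holomorphic function on $G$ by
\[
H(z):=\frac1{b(z)}\int_G\mathcal K_N(z,w)\psi(w)b(w)F(w)\,dv(w).
\]
Applying \eqref{repr} to $bF$, we get
\begin{equation}\label{comm}
\psi(z)F(z)-H(z)=\frac1{b(z)}\int_G\mathcal K_N(z,w)(\psi(z)-\psi(w))b(w)F(w)\,dv(w).
\end{equation}
Since $|\mathcal K_N|\lesssim\rho^{-2m-2}$, the estimate \eqref{vol} gives
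\begin{equation}\label{shell}
\int_{t<\rho(z,w)\leq2t,\ \delta(w)\leq h}|\mathcal K_N(z,w)|\,dv(w)\lesssim\min(1,h/t^2).
\end{equation}
By \eqref{psilip} and \eqref{shell}, the integrands in \eqref{comm} are uniformly integrable as $z$ ranges over $\overline G$. So the right hand side is continuous on $\overline G$. It follows that $H\in A(G)$ and that \eqref{comm} also holds for $z\in\partial G$. We estimate it at such a point.

Suppose first that $\rho(z,a)\leq4C_1s$. Then $|b(z)|\sim1$ and $\langle w\rangle\sim1+\rho(z,w)/s$. We split the integral according to whether $\delta(w)<\eps^2s^2$ or not. By \eqref{psilip}, \eqref{bF} and \eqref{shell},
\[
|\psi F-H|(z)\lesssim\sum_{t\in2^{\mathbb Z}}\frac ts\min\Big(1,\frac{\eps^2s^2}{t^2}\Big)
+\eps\sum_{t\in2^{\mathbb Z}}\min\Big(1,\frac ts\Big)\Big(1+\frac ts\Big)^{-N}\lesssim\eps.
\]

Suppose next that $\rho(z,a)>4C_1s$. Then $\psi(z)=0$. For $w\in\supp\psi$ we have $\rho(z,w)\gtrsim s\langle z\rangle$ and $\delta(w)\lesssim s^2$, so
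\[
|\mathcal K_N(z,w)|\lesssim s^{-2m-2}\langle z\rangle^{-2(m+1+N)}.
\]
By \eqref{vol} and \eqref{bF}, $\int_{\supp\psi}|bF|\,dv\lesssim\eps s^{2m+2}$. Since $|b(z)|^{-1}\sim\langle z\rangle^{2N}$, we obtain $|\psi F-H|(z)\lesssim\eps\langle z\rangle^{-2m-2}$.

Thus \eqref{loc} holds with $e_j:=C\eps(1+\rho(\cdot,a_j)/s)^{-2m-2}$. By \eqref{count}, $\sum_je_j\lesssim\eps$.\hfill$\square$

\subsection{The cost of localization in $A(\Omega)$}

We turn to the opposite estimate. Now the cut-off is an arbitrary nonnegative integrable function, which need not have any regularity or any preferred scale.

\begin{lemma}\label{lem.lower}
Let $\Omega\subset\C^n$, $n\geq2$, and let $\beta>1/(2n-1)$. There are constants $C,s_0>0$ with the following property. Let $\Psi,E\in L^1(\sigma)$ be nonnegative, with $\Psi=0$ outside a set of diameter at most $s_0$. Let $r\geq1$ be an integer and $X\subset A(\Omega)$ a subspace of codimension at most $r$. Suppose that
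\begin{equation}\label{hyp}
\Big|\int\Psi fh\,d\sigma\Big|\leq\|f\|\int E|h|\,d\sigma
\end{equation}
for all $f\in X$ and all $h\in C(\Sigma)$ with $[h\sigma]=0$. Then
\begin{equation}\label{concl}
\int\Psi\,d\sigma\leq Cr^\beta\int E\,d\sigma.
\end{equation}
\end{lemma}

The balls $B(0,1)$ of finitely many charts from Lemma \ref{lem.chart} cover $\Sigma$. We take $s_0$ smaller than a Lebesgue number of this covering. For the rest of this section we may therefore fix one chart and assume that $\Psi=0$ outside $B(0,1)$. On $\overline B(0,4)$ the measures $\sigma$ and $dx$ differ by a smooth positive factor. We also fix an integer $N\geq 1$ with
\begin{equation}\label{N}
\frac1{Q-1}+\frac1{2N}\leq\beta.
\end{equation}

The proof has three parts. First we show that the $r$ conditions defining $X$ are felt only near $r$ points. Away from these points, \eqref{hyp} says that the real function $\Psi$ almost satisfies the tangential Cauchy--Riemann equations, so its local averages vary slowly. A Hardy inequality then gives \eqref{concl}.

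\subsubsection{The exceptional set}

For a finite nonempty set $Z\subset\He$ we write $\Delta(x):=\min_{z\in Z}d(x,z)$.

\begin{lemma}\label{lem.Z}
There are a number $\Lambda$ with $1\leq\Lambda\lesssim r^{1/(2N)}$ and a set $Z\subset\overline B(0,2)$, with $0\in Z$ and $\#Z\leq r+1$, such that the following holds. For every $x\in\overline B(0,2)\setminus Z$ there is $f\in X$, holomorphic near $\overline\Omega$, with
\[
\|f\|\leq2,\qquad|f|\geq\tfrac14\ \text{ on }B\Big(x,\frac{\Delta(x)}{4\Lambda}\Big).
\]
\end{lemma}

\noindent\textbf{Proof.} Consider the functions
\[
b_{x,t}:=\Big(1+\frac{\Phi(\cdot,x)}{Mt^2}\Big)^{-N}.
\]
They are holomorphic near $\overline\Omega$ and bounded by $1$ on $\overline\Omega$. By \eqref{chart} we can choose first the constant $M$, and then $\Lambda=C'r^{1/(2N)}$ with a large constant $C'$, so that
\begin{equation}\label{bump}
|b_{x,t}|\geq\frac12\ \text{ on }B(x,t),\qquad
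|b_{x,t}|\leq\frac1{4r}\ \text{ on }\Sigma\setminus B(x,\Lambda t),
\end{equation}
whenever $x\in\overline B(0,2)$ and $0<t\leq1/\Lambda$. Call such a pair $(x,t)$ \emph{good} if some $f\in X$, holomorphic near $\overline\Omega$, satisfies $\|f\|\leq2$ and $|f|\geq1/4$ on $B(x,t)$. Otherwise call it \emph{bad}.

There cannot be $r+1$ bad pairs $(x_i,t_i)$ for which the balls $B(x_i,\Lambda t_i)$ are disjoint. Indeed, $X$ would contain a function $f=\sum_ic_ib_{x_i,t_i}$ with $\max_i|c_i|=1$. By \eqref{bump}, $\|f\|\leq1+1/4$. If $|c_i|=1$, then $|f|\geq1/2-1/4$ on $B(x_i,t_i)$, so that this pair is good.

Fix $k\geq1$ and consider the bad pairs with $t\geq1/k$. Select a pair $(x_1,t_1)$ whose radius is at most twice the infimum of their radii. Discard all pairs $(x,t)$ for which $B(x,\Lambda t)$ meets $B(x_1,\Lambda t_1)$. Each discarded pair satisfies $d(x,x_1)\leq3\Lambda t$. Repeat with the remaining pairs. By the preceding paragraph, the process stops after at most $r$ steps.

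Adding arbitrary points if necessary, we obtain an $r$-tuple in $\overline B(0,2)$ such that, for every bad pair $(x,t)$ with $t\geq1/k$, one of its entries is within distance $3\Lambda t$ of $x$. Pass to a convergent subsequence of these tuples as $k\to\infty$. Let $Z$ consist of the entries of the limit and of the point $0$. Then
\[
\Delta(x)\leq3\Lambda t\quad\text{for every bad pair }(x,t).
\]
If $x\in\overline B(0,2)\setminus Z$, then $0<\Delta(x)\leq2$. Hence $t=\Delta(x)/(4\Lambda)$ lies in $(0,1/\Lambda]$, and the pair $(x,t)$ must be good.\hfill$\square$

\subsubsection{Testing the tangential Cauchy--Riemann equations}

For a function $\varphi$ on $\He$ put $\varphi_{x,t}(z):=t^{-Q}\varphi(t^{-1}\cdot(x^{-1}z))$. Let $Z$ and $\Lambda$ be given by Lemma \ref{lem.Z}.

\begin{lemma}\label{lem.test}
Let $\varphi\in C_c^\infty(\He)$ be real, with $\int\varphi=0$. For every sufficiently large $\kappa\geq1$, the threshold depending only on $\varphi$, we have
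\begin{equation}\label{test}
\Big|\int\Psi\,\varphi_{x,t}\,dz\Big|\lesssim_\varphi t^{-Q}\int_{B(x,\kappa t)}E\,dz
\end{equation}
whenever $x\in\overline B(0,2)\setminus Z$ and $0<t\leq\Delta(x)/(4\kappa\Lambda)$.
\end{lemma}

\noindent\textbf{Proof.} Since $\varphi$ has integral zero, it is the divergence of a smooth, compactly supported real vector field. Expanding this field in the frame $X_0,\dots,X_{2n-2}$ gives $\varphi=\sum_{i\geq0}X_ig_i$. Since $X_0g_0=X_1(X_2g_0)-X_2(X_1g_0)$, we can rewrite this as
\[
\varphi=\sum_{i=1}^{2n-2}X_iu_i,
\]
with real $u_i\in C_c^\infty(\He)$. Take $\kappa$ so large that $B(0,\kappa)$ contains their supports. The horizontal field
\[
V:=t\sum_{i=1}^{2n-2}(u_i)_{x,t}X_i
\]
is supported in $B(x,\kappa t)\subset B(0,3)$, and $\dv V=\varphi_{x,t}$.

Let $J$ be the complex structure of $\C^n$. It preserves the complex tangent spaces of $\Sigma$, so it acts on the frame $X_1,\dots,X_{2n-2}$ by a smooth real matrix. Consequently, the complex field $W:=V+iJV$ satisfies
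\begin{equation}\label{W}
\re\dv W=\varphi_{x,t},\qquad|\dv W|\lesssim_\varphi t^{-Q}.
\end{equation}
Moreover, $WF=0$ for every function $F$ that is holomorphic near $\supp W$.

Let $f$ be the function provided by Lemma \ref{lem.Z} at $x$. We have $|f|\geq1/4$ on $B(x,\kappa t)$ and $Wf=0$. Define $h\in C(\Sigma)$, supported in this ball, by
\[
h\,d\sigma:=\dv(W/f)\,dz=\frac{\dv W}{f}\,dz.
\]
We claim that $[h\sigma]=0$. By a partition of unity, it suffices to check that $\int F\dv(\eta W/f)\,dz=0$ for $F\in A(\Omega)$ and smooth $\eta$ with small support. On this support $F$ is the uniform limit of translates of itself that are holomorphic near the support. For these translates the identity follows by integration by parts.

Now \eqref{hyp} gives
\[
\Big|\int\Psi\dv W\,dz\Big|\leq8\int E\,|\dv W|\,dz.
\]
Since $\Psi$ is real, taking real parts and using \eqref{W} proves \eqref{test}.\hfill$\square$

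\subsubsection{Proof of Lemma \ref{lem.lower}}

Fix $\chi\in C_c^\infty(B(0,1))$ with $\chi\geq0$ and $\chi=1$ on $B(0,1/2)$. The function
\[
U(x,t):=\int\Psi\,\chi_{x,t}\,dz
\]
is smooth on $\He\times(0,\infty)$. By left invariance and homogeneity, each of the functions $t\partial_tU$ and $tX_iU$, $1\leq i\leq2n-2$, has the form $\int\Psi\varphi_{x,t}\,dz$, with a real $\varphi\in C_c^\infty(B(0,1))$ determined by $\chi$. These functions $\varphi$ have integral zero, because $\int\chi_{x,t}$ does not depend on $(x,t)$. Choose one $\kappa$ for which Lemma \ref{lem.test} applies to all of them. For $x\in\He\setminus Z$ put
\[
t(x):=\frac{\Delta(x)}{4\kappa\Lambda},\qquad u(x):=U(x,t(x)).
\]
The function $u$ is nonnegative and locally Lipschitz on $\He\setminus Z$. Since $t(x)\leq d(x,0)/4$ and $\Psi=0$ outside $B(0,1)$, it vanishes outside $B(0,4/3)$. We have $|\nabla\Delta|\lesssim1$ almost everywhere. Thus the chain rule and \eqref{test} give
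\begin{equation}\label{grad}
\Delta(x)|\nabla u(x)|\lesssim\Lambda\,t(x)^{-Q}\int_{B(x,\kappa t(x))}E\,dz
\end{equation}
for almost every $x\in B(0,2)$.

If $d(x,z)<\kappa t(x)$, then $d(x,z)<\Delta(x)/4$, and so $t(x)\sim t(z)$. Integrating \eqref{grad} and using Fubini's theorem, we obtain
\begin{equation}\label{up}
\int\Delta|\nabla u|\,dx\lesssim\Lambda\int E\,d\sigma.
\end{equation}
On the other hand, if $d(x,z)<t(z)/4$, then $\frac34t(z)\leq t(x)\leq\frac54t(z)$. In this case $d(x,z)<t(x)/2$, and so $\chi_{x,t(x)}(z)\gtrsim t(z)^{-Q}$. Since $\Psi\geq0$ and $Z$ is a null set, Fubini's theorem yields
\begin{equation}\label{down}
\int\Psi\,d\sigma\lesssim\int u\,dx.
\end{equation}
Finally, Lemma \ref{lem.Hardy} in the Appendix gives
\[
\int u\,dx\lesssim r^{1/(Q-1)}\int\Delta|\nabla u|\,dx.
\]
Together with \eqref{up}, \eqref{down}, the bound $\Lambda\lesssim r^{1/(2N)}$ and \eqref{N}, this proves \eqref{concl}.\hfill$\square$

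\section{Nonexistence of bounded projections onto copies of $A(\Omega)$}\label{sec.proj}

The atomic part found in Proposition \ref{prop.atom} links the two estimates of Section \ref{sec.loc}. The argument needs no complex structure on the ambient space.

\begin{lemma}\label{lem.transfer}
Let $\Omega\subset\C^n$, $n\geq2$, and let $Y\subset C(K)$ have the localization property of order $\alpha$. If the inclusion $P(\Omega)\to A(\Omega)^*$ factors through $Y^*$, then $\alpha\geq2n-1$.
\end{lemma}

\noindent\textbf{Proof.} Write the inclusion as $TS$, and let $\pi,\Theta,\Gamma,L,\phi,\theta$ be given by Proposition \ref{prop.atom}. These objects stay fixed throughout the proof. Fix also $\beta>1/(2n-1)$, and let $\eps\in(0,1/2)$.

For $k\geq1$ and $y\in L$ put $p_y:=e^{-k\Phi(\cdot,\phi(y))}\in A(\Omega)$. Then $\|p_y\|=p_y(\phi(y))=1$, and $p_y\to0$ on $\Sigma\setminus\{\phi(y)\}$ as $k\to\infty$. By dominated convergence we can fix $k$ so that
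\begin{equation}\label{I}
I:=\int_{(\Sigma\times L\times\Sigma)\setminus\Gamma}|p_y(x)p_y(x')|\,d|\Theta|<\eps.
\end{equation}

For $s>0$, to be chosen, take $\psi_j,e_j,Y_j$ from the localization property. Keep only those indices $j$ for which $\supp\psi_j$ meets $L$. For each of them choose $y_j\in L\cap\supp\psi_j$, write $p_j:=p_{y_j}$, and consider the measure
\[
\Xi_j:=\psi_j(y)p_j(x)p_j(x')\,\Theta-\theta(y_j)\psi_j(y)\mathbf 1_\Gamma\,|\Theta|.
\]
The density of $\sum_j|\Xi_j|$ with respect to $|\Theta|$ is at most $2$. As $s\to0$ it converges pointwise:
\begin{itemize}
\item if $y\notin L$, it vanishes as soon as $s<\dist(y,L)$;
\item if $y\in L$ and $(x,y,x')\notin\Gamma$, it tends to $|p_y(x)p_y(x')|$;
\item on $\Gamma$ it equals $\sum_j\psi_j(y)|p_j(\phi(y))^2\theta(y)-\theta(y_j)|$, which tends to $0$.
\end{itemize}
Here we used the continuity of $\phi$ and $\theta$. It follows that $\sum_j\|\Xi_j\|\to I$. By \eqref{I}, we can fix $s$ so small that
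\begin{equation}\label{Xi}
\sum_j\|\Xi_j\|<\eps,
\end{equation}
and that each set $\phi(L\cap\supp\psi_j)$ has diameter at most the number $s_0$ of Lemma \ref{lem.lower}.

Using Proposition \ref{prop.atom}(i), define nonnegative functions $\Psi_j,E_j\in L^1(\sigma)$ by
\begin{align*}
\Psi_j\sigma&:=\text{the $x$-marginal of }\psi_j(y)\mathbf 1_\Gamma|\Theta|,\\
E_j\sigma&:=\text{the sum of the $x$-marginals of }|\Xi_j|\text{ and }\|T\|\,e_j(y)|\pi|.
\end{align*}
Then $\Psi_j=0$ outside $\phi(L\cap\supp\psi_j)$. By (L1), (L2) and \eqref{Xi},
\begin{equation}\label{sums}
\sum_j\int\Psi_j\,d\sigma=|\Theta|(\Gamma),\qquad\sum_j\int E_j\,d\sigma\lesssim\eps.
\end{equation}
By (L3), the subspace
\[
\mathcal X_j:=\{f\in A(\Omega)\mid\langle T\xi,p_jf\rangle=0\text{ for all }\xi\in Y_j^\perp\}
\]
has codimension at most $r:=\lceil C\eps^{-\alpha}\rceil$.

We check that $\Psi_j$, $E_j$ and $\mathcal X_j$ satisfy \eqref{hyp}. Let $f\in\mathcal X_j$, and let $h\in C(\Sigma)$ satisfy $[h\sigma]=0$. Since $A(\Omega)$ is an algebra, $[p_jh\sigma]=0$. By Proposition \ref{prop.atom}(ii), the measure $\nu:=\nu_{p_jh}$ annihilates $Y$. Hence \eqref{triple}, \eqref{locdual} and the definition of $\mathcal X_j$ give
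\begin{align*}
\Big|\int h(x)f(x')\,\psi_j(y)p_j(x)p_j(x')\,d\Theta\Big|
&=|\langle T[\psi_j\nu],p_jf\rangle|\\
&\leq\|T\|\,\|f\|\dist([\psi_j\nu],Y_j^\perp)\\
&\leq\|T\|\,\|f\|\int|h(x)|e_j(y)\,d|\pi|.
\end{align*}
Since $x=x'$ on $\Gamma$, the integral on the left equals
\[
\theta(y_j)\int\Psi_jfh\,d\sigma+\int h(x)f(x')\,d\Xi_j.
\]
This proves \eqref{hyp}.

We now apply Lemma \ref{lem.lower} for each $j$ and add the resulting inequalities. By \eqref{sums},
\[
0<|\Theta|(\Gamma)\lesssim r^\beta\eps\lesssim\eps^{1-\alpha\beta}.
\]
Neither $\Gamma$ nor the constants depend on $\eps$. Letting $\eps\to0$, we find that $\alpha\beta\geq1$. As $\beta>1/(2n-1)$ was arbitrary, $\alpha\geq2n-1$.\hfill$\square$

\bigskip

\noindent\textbf{Proof of Theorem \ref{th.main}.} Suppose that $A(\Omega)^*$ is isomorphic to a complemented subspace of $A(G)^*$. Then the identity of $A(\Omega)^*$ factors through $A(G)^*$, and so does its restriction to $P(\Omega)$. By Lemma \ref{lem.upper}, $A(G)$ has the localization property of order $2m+1/2$. Since $n\geq2$, Lemma \ref{lem.transfer} gives
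\[
2m+\tfrac12\geq2n-1\geq2m+1,
\]
a contradiction. This proves (b). Part (a) follows by taking adjoints.\hfill$\square$

\begin{remark}
The space $C(K)$ has the localization property of order $0$, and the property of a given order is preserved by finite direct sums. Therefore Theorem \ref{th.main} remains true when $A(G)$ is replaced by $A(G_1)\oplus\dots\oplus A(G_k)\oplus C(K)$, where $K$ is a compact metric space and every $G_i$ has dimension less than $n$.
\end{remark}

For balls we obtain a complete answer, which also covers $H^\infty$ with its usual weak$^*$ topology.

\begin{theorem}\label{th.balls}
For integers $n,m\geq1$ the following are equivalent:
\begin{itemize}
\item[(i)] $n\leq m$;
\item[(ii)] $A(\B_n)$ is isomorphic to a complemented subspace of $A(\B_m)$;
\item[(iii)] $A(\B_n)^*$ is isomorphic to a complemented subspace of $A(\B_m)^*$;
\item[(iv)] the identity of $H^\infty(\B_n)$ factors through $H^\infty(\B_m)$ by weak$^*$ continuous operators.
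\end{itemize}
\end{theorem}

\noindent\textbf{Proof.} If $n\leq m$, composition with the coordinate projection $\B_m\to\B_n$, followed by restriction to $\B_n\times\{0\}$, gives (ii) and (iv). Duality shows that (ii) implies (iii), and Theorem \ref{th.main} shows that (iii) implies (i).

Assume (iv). Radial dilations show that the unit ball of $A(\B_n)$ is weak$^*$ dense in that of $H^\infty(\B_n)$. Hence $P(\B_n)$ is the canonical predual of $H^\infty(\B_n)$, and the identity of $P(\B_n)$ factors through $P(\B_m)$.

The space $P(\B_m)$ is complemented in $A(\B_m)^*$. This follows from three facts proved in \cite[Chapter 9]{Ru}. Every measure $\mu$ on the sphere is uniquely the sum of a Henkin measure $\mu_H$ and a totally singular measure, and these two are mutually singular. Every annihilating measure is a Henkin measure. Every Henkin measure differs from an absolutely continuous measure by an annihilating one. Thus $[\mu]\mapsto[\mu_H]$ is a contractive projection onto $P(\B_m)$.

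It follows that the inclusion $P(\B_n)\to A(\B_n)^*$ factors through $A(\B_m)^*$. Lemmas \ref{lem.upper} and \ref{lem.transfer} now exclude $n>m$.\hfill$\square$

\bigskip

The proof needs both operators of the factorization to be represented by measures. For this reason it gives no information about quotient maps between ball algebras, or about isomorphisms between the spaces $H^\infty(\B_n)$ that are not weak$^*$ continuous. It also does not decide whether two strictly pseudoconvex domains of the same dimension always give isomorphic spaces.

\appendix
\section*{Appendix}
\setcounter{section}{1}

\subsection{A Hardy inequality with finitely many poles}

We use the Sobolev form of the isoperimetric inequality on $\He$ (see \cite{Pa} and \cite[Chapter IV]{VSC}): for compactly supported Lipschitz functions $g$,
\begin{equation}\label{Sob}
\|g\|_{L^{Q/(Q-1)}}\lesssim\|\nabla g\|_{L^1}.
\end{equation}
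The next lemma follows from it by Maz'ya's truncation method \cite{Ma}.

\begin{lemma}\label{lem.Hardy}
Let $Z\subset\He$ be a nonempty set of at most $r$ points, and let $\Delta$ be the distance to $Z$. If $u\geq0$ is locally Lipschitz on $\He\setminus Z$ and vanishes outside a bounded set, then
\[
\int u\,dx\leq C_n\,r^{1/(Q-1)}\int\Delta\,|\nabla u|\,dx.
\]
\end{lemma}

\noindent\textbf{Proof.} For $k\in\mathbb Z$ put
\[
u_k:=\min\{1,(2^{-k}u-1)_+\},\qquad m_k:=|\{u>2^{k+1}\}|<\infty.
\]
Fix $k$ with $m_k>0$. With a small constant $c>0$ depending only on $n$, let
\[
\tau:=c\,m_k^{1/Q}r^{-1/(Q-1)},\qquad\eta:=\min\{1,(\Delta/\tau-1)_+\}.
\]
Then
\[
|\{\eta\neq1\}|\lesssim r\tau^Q\leq c^Qm_k,\qquad
\int|\nabla\eta|\,dx\lesssim r\tau^{Q-1}=c^{Q-1}m_k^{(Q-1)/Q}.
\]
The function $\eta u_k$ is Lipschitz and compactly supported. If $c$ is small, it equals $1$ on a set of measure at least $m_k/2$. Since $\eta\leq\Delta/\tau$, inequality \eqref{Sob} gives
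\[
m_k^{(Q-1)/Q}\lesssim c^{Q-1}m_k^{(Q-1)/Q}+\frac1\tau\int\Delta|\nabla u_k|\,dx.
\]
For small $c$ the first term on the right can be absorbed. Multiplying by $\tau$, we obtain
\[
m_k\lesssim r^{1/(Q-1)}\int\Delta|\nabla u_k|\,dx.
\]
It remains to multiply by $2^k$ and sum over $k$, because $\sum_k2^km_k\sim\int u$ and $\sum_k2^k|\nabla u_k|\leq|\nabla u|$ almost everywhere.\hfill$\square$

\subsection{The support function and the reproducing formula}

We explain how Proposition \ref{prop.Phi} follows from the literature. This subsection is not needed for balls.

Forn\ae ss's embedding theorem \cite{Fo} provides a pseudoconvex neighborhood $\mathcal O$ of $\overline\Omega$, a holomorphic embedding $\iota:\mathcal O\to\C^M$, and a bounded, smooth, strongly convex domain $\mathcal C\subset\C^M$, such that $\Omega=\iota^{-1}(\mathcal C)$ and $\iota$ is transversal to $\partial\mathcal C$. Write $\mathcal C=\{\gamma<0\}$, with a smooth defining function $\gamma$ whose real Hessian is positive definite on $\overline{\mathcal C}$. Put $\delta:=-\gamma\circ\iota$ and
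\[
\Phi(z,w):=\delta(w)+\sum_{k=1}^M\frac{\partial\gamma}{\partial\zeta_k}(\iota(w))\,(\iota_k(w)-\iota_k(z)).
\]
Strong convexity gives
\[
2\re\Phi(z,w)\geq\delta(z)+\delta(w)+c|\iota(z)-\iota(w)|^2,
\]
which implies \eqref{RePhi}. By Hefer's lemma, $\iota_k(w)-\iota_k(z)=\sum_jh_{kj}(z,w)(w_j-z_j)$ with holomorphic $h_{kj}$. This produces the functions $q_j$.

Let $q:=\sum_jq_j(z,w)\,dw_j$. For $N\geq1$, the weighted formula of Berndtsson and Andersson \cite{BA} states that
\[
F(z)=C_{n,N}\int_\Omega F(w)\Big(\frac{\delta(w)}{\Phi(z,w)}\Big)^{n+1+N}\Big(\overline\partial_w\frac q\delta\Big)^n,\qquad F\in A(\Omega),\ z\in\Omega.
\]
The form
\[
\delta^{n+1}\Big(\overline\partial_w\frac q\delta\Big)^n=\delta\,(\overline\partial_wq)^n-n\,\overline\partial\delta\wedge q\wedge(\overline\partial_wq)^{n-1}
\]
is smooth up to the boundary and holomorphic in $z$. Hence the formula is of the type \eqref{repr}.

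\end{document}
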